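\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\Cc{{\mathcal C}_c^+}
\def\one{\mathbf 1}
\def\dist{\mathrm{dist}}
\def\eps{\varepsilon}
\def\F{\mathcal F}
\def\I{\mathcal I}
\def\J{\mathcal J}
\def\HH{{\mathbb H}}
\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\XX{{\mathbb X}}

\begin{document}

\title{Sharp convergence results for random polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition for random polarizations to converge almost
surely to the symmetric decreasing rearrangement in dimension
$d\ge2$. It contains both convergence theorems of Burchard and
Fortier, requires no independence, and is necessary as well as
sufficient for a class that includes all independent
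rotation-invariant sequences. We also find the best rate of
convergence that independent, centrally symmetric distributions can
achieve on $\RR^d$: for Lipschitz functions, the expected error
after $n$ steps is $\exp(-\Theta(\sqrt{n\log n}))$. The previous
upper bounds were powers of $n$. Finally, we prove that random
Steiner symmetrizations converge exponentially, without assuming
convexity.
\end{abstract}
\maketitle

\section{Introduction}

A polarization compares the values of a function at pairs of mirror
points and puts the larger one at the point nearer to the origin.
Its effect on an integral functional can often be read off from an
elementary inequality. To turn such an observation into a geometric
inequality, one needs polarizations whose compositions approach the
symmetric decreasing rearrangement $f^*$. The simplest way to
produce them is to draw their parameters $W_i$ at random. This raises
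two questions: for which distributions is it true that
$$
S_{W_1\dots W_n}f\longrightarrow f^*\quad\text{almost surely},
$$
and how fast can the convergence be?

Burchard and Fortier~\cite{BF} gave two sufficient conditions, one
for independent and one for i.i.d.\ sequences. For uniformly
distributed parameters and Lipschitz functions on $\RR^d$, they bounded
the expected uniform distance from $f^*$ by a multiple of $n^{-1/(d+1)}$, and
they showed that no centrally symmetric distributions do better than
$2^{-n}$. They expected weaker hypotheses to suffice for convergence.
They also asked whether polarizations are limited to a power law, and
whether random Steiner symmetrizations converge exponentially.

We address all three points. For independent uniform directions,
convergence turns out to be decided by a single series, formed from
the distances of the mirrors from the origin. If these distances are
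suitably scheduled, the expected error decays like
$\exp(-c\sqrt{n\log n})$, and only the constant $c$ can be improved.
For Steiner symmetrization, the convergence is exponential.

\section{Main results}

We adopt the setting of~\cite{BF}, and assume throughout that
$d\ge2$. The space $\XX$ is $\SS^d$, $\RR^d$, or $\HH^d$, with
distance $d(x,y)$, volume $m$, and origin $o$. We write
$|x|=d(x,o)$. The open ball of radius $\rho$ about $x$ is
$B_\rho(x)$, and $B_\rho=B_\rho(o)$; it is empty for $\rho\le0$. All
sets and functions are Borel. The centered ball with the volume of
$A$ is $A^*$, and the {\bf symmetric decreasing rearrangement} of
$f\ge0$ is defined by $\{f^*>t\}=\{f>t\}^*$. The nonnegative
continuous functions of compact support form the space $\Cc(\XX)$.

Let $\omega=(r,u)$ with $r>0$ and $u\in\SS^{d-1}$; on the sphere we
always take $r\le\pi$. Let $\sigma_\omega$ be the reflection that
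sends $o$ to the point with normal coordinates $(r,u)$, and put
$H^+_\omega=\{x:|x|\le|\sigma_\omega x|\}$. The {\bf polarization}
of $f$ is
$$
S_\omega f(x)=
\begin{cases}
\max\{f(x),f(\sigma_\omega x)\},& x\in H_\omega^+,\\
\min\{f(x),f(\sigma_\omega x)\},& x\notin H_\omega^+,
\end{cases}
$$
and $S_{\omega_1\dots\omega_n}=S_{\omega_n}\circ\dots\circ
S_{\omega_1}$. On $\RR^d$, the {\bf Steiner symmetrization} $S_uf$
is obtained by taking the symmetric decreasing rearrangement about
$u^\perp$ on every line parallel to $u$.

We use the following standard facts freely, see~\cite[Section
2]{BF}. These rearrangements act level set by level set, preserve
order and volume, and contract $L_p$-distances for $1\le p\le\infty$.
They do not increase the {\bf modulus of continuity}
$\eta(\delta)=\sup_{d(x,y)\le\delta}|f(x)-f(y)|$. They fix $f^*$, so
the distance from $f^*$ never grows along a sequence.

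The {\bf folding map} $\tau_\omega$ is the identity on $H^+_\omega$
and equals $\sigma_\omega$ elsewhere. In the limit $r\to0$ we obtain
a reflection $\sigma_u$ that fixes $o$, and a map $\tau_u$ that
applies $\sigma_u$ to the points $(t,\xi)$ with
$\langle\xi,u\rangle>0$ and fixes the others. A set
$G\subset\SS^{d-1}$ has {\bf dense orbits} if, for each
$x\in\SS^{d-1}$, the points $\tau_{u_n}\cdots\tau_{u_1}x$ with
$n\ge0$ and $u_i\in G$ are dense in $\SS^{d-1}$. The whole sphere has
this property, and so do suitable sets of $d+1$
directions~\cite{BCD}.

\begin{thm}[Convergence of random polarizations]\label{thm:main}
Let $W_i=(R_i,U_i)$, $i\ge1$, be random parameters with $R_i>0$, not
necessarily independent, and let $\F_i$ be the $\sigma$-algebra
generated by $W_1,\dots,W_i$. Suppose that $G\subset\SS^{d-1}$ has
dense orbits, and that
\begin{equation}\label{eq:hyp}
\sum_{i=1}^\infty\ \min_{v\in G_0}
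E\bigl(R_i\one_{\{R_i<\rho,\ d(U_i,v)<\rho\}}\mid\F_{i-1}\bigr)
=\infty\quad\text{almost surely}
\end{equation}
for each $\rho>0$ and each finite non-empty $G_0\subset G$. Then
\begin{equation}\label{eq:concl}
P\Bigl(\lim_{n\to\infty}\|S_{W_1\dots W_n}f-f^*\|_\infty=0
\quad\forall f\in\Cc(\XX)\Bigr)=1.
\end{equation}
\end{thm}

For $d\ge2$, both main theorems of~\cite{BF} are special cases.
Theorem 2.1 there assumes that the $W_i$ are independent and that
$\sum_iP(d(\sigma_{W_i}a_i,b_i)<\eps)=\infty$ for all $\eps>0$ and
all bounded sequences with $|b_i|\ge|a_i|+2\eps$. Given a small
$\rho$, take $a_i=o$ and $b_i=(\rho/2,v_i)$, where $v_i$ attains the
minimum in Eq.~\eqref{eq:hyp}. For small $\eps$, the $i$-th term in
Eq.~\eqref{eq:hyp} is at least
$\frac\rho4P(d(\sigma_{W_i}o,b_i)<\eps)$, so the series diverges.
Theorem 2.2 of~\cite{BF} concerns i.i.d.\ variables for which
$G=\{u:(0,u)\text{ lies in the support of }W_1\}$ has dense orbits.
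In that case the terms in Eq.~\eqref{eq:hyp} are constant and
positive.

When the directions are spread out, our condition cannot be weakened.

\begin{thm}[Necessary and sufficient condition]\label{thm:iff}
Let the $W_i$ be independent. Suppose there is a measure $\beta$ on
$\SS^{d-1}$, whose support has dense orbits, such that
$P(R_i\in A,\,U_i\in B)\ge P(R_i\in A)\,\beta(B)$ for all $i,A,B$.
Then Eq.~\eqref{eq:concl} holds if and only if
\begin{equation}\label{eq:iff}
\sum_{i=1}^\infty E\bigl(R_i\one_{\{R_i<\rho\}}\bigr)=\infty
\quad\text{for every }\rho>0.
\end{equation}
\end{thm}

This applies to every independent sequence with rotation-invariant
distributions. For example, if the $U_i$ are i.i.d.\ uniform and
$R_i=i^{-\gamma}$ with $\gamma\ge0$, then Eq.~\eqref{eq:concl} holds
exactly for $0<\gamma\le1$. None of these examples satisfies the
hypotheses of~\cite{BF}.

Our remaining results are quantitative and concern $\RR^d$. Let
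$\nu_\delta$ be the uniform probability measure on
$(0,2\delta)\times\SS^{d-1}$. We call $W=(R,U)$ {\bf centrally
symmetric} if $(R,-U)$ has the same distribution as $W$.

\begin{thm}[Optimal rate for random polarizations]\label{thm:rate}
Let $\XX=\RR^d$.
\begin{enumerate}
\item[(a)] There are a constant $c=c(d)>0$ and a sequence of
independent variables $W_i$, each distributed according to one of the
measures $\nu_\delta$, with the following property. For every bounded
$f\ge0$ supported in $B_L$ and all $n\ge n_0(d,L)$,
$$
E\|S_{W_1\dots W_n}f-f^*\|_1\le\|f\|_\infty\,e^{-c\sqrt{n\log n}}.
$$
If $f$ is continuous with modulus $\eta$, then also
$$
E\|S_{W_1\dots W_n}f-f^*\|_\infty
\le5\,\eta\bigl(e^{-c\sqrt{n\log n}}\bigr).
$$
\item[(b)] There is a Lipschitz function $f\in\Cc(\RR^d)$ such that
$$
E\|S_{W_1\dots W_n}f-f^*\|_\infty\ge\tfrac14\,e^{-4\sqrt{n\log n}}
\qquad(n\ge2)
$$
for every sequence of independent, centrally symmetric $W_i$.
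\end{enumerate}
\end{thm}

The sequences in part (b) are those for which~\cite[Proposition
6.1a]{BF} gives the lower bound $2^{-n}$. For Steiner
symmetrization, we measure the error by the {\bf excess moment of
inertia}
$$
\J(f)=\int_{\RR^d}\bigl(f(x)-f^*(x)\bigr)|x|^2\,dx\ \ge0.
$$

\begin{thm}[Exponential convergence of Steiner symmetrizations]
\label{thm:Steiner}
Let the $U_i$ be independent and uniform on $\SS^{d-1}$. If $f\ge0$
and $\int f|x|^2\,dx<\infty$, then
\begin{equation}\label{eq:J}
E\,\J(S_{U_1\dots U_n}f)\le(1-1/d)^n\,\J(f),
\end{equation}
with equality for the indicator function of any ball. If $f$ is
bounded and supported in $B_L$, then
\begin{equation}\label{eq:S1}
E\|S_{U_1\dots U_n}f-f^*\|_1\le\sqrt{2d}\;m(B_L)\,\|f\|_\infty\,
e^{-\frac n{2d}}.
\end{equation}
If it is also continuous with modulus $\eta$, then
\begin{equation}\label{eq:Sinf}
E\|S_{U_1\dots U_n}f-f^*\|_\infty\le5\sqrt d\;
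\eta\bigl(Le^{-\frac n{2d(d+1)}}\bigr).
\end{equation}
\end{thm}

For Lipschitz functions, Markov's inequality and the Borel-Cantelli
lemma turn the upper bounds in both theorems into almost sure rates
of the same form.

\section{Related work and outline of the proofs}

Almost sure convergence of independent polarizations was proved by
Van Schaftingen~\cite{VS} under a uniform lower bound on the
distributions, which was then relaxed in~\cite{BF}. Burchard,
Chambers, and Dranovski~\cite{BCD} showed that $G$ has dense orbits
if it lies in no closed hemisphere and its reflections generate a
dense subgroup of $O(d)$. Dekeyser and Van Schaftingen~\cite{DVS}
treated time-homogeneous Markov sequences under recurrence and
continuity assumptions, and proved that an i.i.d.\ sequence converges
if and only if each non-symmetric set is changed with positive
probability. They also have an abstract criterion for general
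processes. Its hypothesis is the divergence of a series of conditional
expected drops of an asymmetry functional over blocks of steps, each
minimized over a family of non-symmetric states. By contrast,
Eq.~\eqref{eq:hyp} involves only the distribution of the parameters.

For uniformly distributed polarizations, the expected $L_1$-error is
$O(n^{-1})$ \cite[Proposition 5.2]{BF}, and this order is
sharp~\cite{B,F}. Burchard~\cite{B} asked how the rate depends on the
distribution. The best rate we know of for $d\ge2$ is
$O(n^{-(2-1/d)}(\log n)^{1-1/d})$, which Fortier~\cite{F} obtains for
a set by adapting each distribution to the current state. The same
paper gives exponentially convergent sequences for compact sets of
finite perimeter on the line. It also shows that uniform polarizations
remove the volume outside a fixed larger ball exponentially fast;
Lemma~\ref{lem:stage} is an estimate of this kind whose rate does not
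deteriorate as the two radii approach each other.

Klartag~\cite{K} proved that $Cd^4\log^2(1/\eps)$ Steiner
symmetrizations bring a convex body within a factor $1\pm\eps$ of a
ball. Coupier and Davydov~\cite{CD} obtained the corresponding rate
$e^{-c\sqrt n}$ for random directions. Both proofs pass through
Minkowski symmetrization, for which~\cite{CD} finds the same factor
$1-1/d$ as in Eq.~\eqref{eq:J}, and both need convexity. For general
sets we know only of the power laws in~\cite[Corollary 5.4]{BF}.
Proposition~\ref{prop:convex} reduces Klartag's bound to
$3d^2\log(4/\eps)$.

The proof of Theorem~\ref{thm:main} starts from the functional
$\I(f)=\int_\XX f(x)|x|\,dm(x)$ and the identity
\begin{equation}\label{eq:identity}
\I(f)-\I(S_\omega f)=\int_\XX[f(y)-f(\sigma_\omega y)]^+\,
\bigl[\,|y|-|\sigma_\omega y|\,\bigr]^+dm(y)
\end{equation}
of~\cite[Lemma 4.1]{BF}. We borrow the telescoping and compactness
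arguments of that paper, in the conditional form used in~\cite{DVS}.
The new difficulty comes from radial functions that are not
decreasing. If such a function is Lipschitz, both factors in
Eq.~\eqref{eq:identity} are $O(r)$, and $\sum R_i^2$ may well be
finite. We therefore use $\I$ only to show that the limit is radial.
Its monotonicity comes from a separate, deterministic argument that
follows a single point to the origin.

For Theorem~\ref{thm:rate}a we view a polarization as a motion of
particles and holes, and follow a tagged point, as is customary for
exclusion processes. At each step, either this point is free to move
in the right direction, or a definite volume of other points is. It
follows that $O(M)$ steps shrink the layer in which a set differs
from a ball by a factor $M^{1/(d+1)}$, up to an error $e^{-M}$. The
step size is then reduced, much as in Shell's sorting
method~\cite{Sh}. Precision $e^{-M}$ is reached after
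$O(M^2/\log M)$ steps. The lower bound rests on the remark that some
range of scales must receive few steps.

The moment of inertia was used by Vol\v ci\v c~\cite{V} to prove
convergence of random Steiner symmetrizations. We observe that its
expectation after one step involves the third moment of the chord
lengths, which is largest for the ball. Extremal properties of this
type are well known in integral geometry, see for instance~\cite{C};
we include the short proof.

Some questions remain open. We have not determined the best constant
in the exponent in Theorem~\ref{thm:rate}. Its lower bound concerns
expectations, and does not exclude faster convergence along typical
sample paths or along well-chosen deterministic sequences.

\section{Almost sure convergence}

Let $\mathcal R$ be the set of radial functions in $\Cc(\XX)$.
Distances between functions in this section are uniform distances.
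Away from $\mathcal R$, the drop of $\I$ is of first order in $r$.

\begin{lem}[First-order drop of $\I$]\label{lem:drop}
Let $G$ have dense orbits, and let $\mathcal K\subset\Cc(\XX)$ be
compact and disjoint from $\mathcal R$. There are a finite set
$G_0\subset G$ and constants $c,\rho>0$ such that each
$h\in\mathcal K$ admits a $v\in G_0$ with
$$
\I(h)-\I(S_{(r,u)}h)\ge cr\qquad\text{whenever }0<r<\rho,\
d(u,v)<\rho.
$$
\end{lem}

\begin{proof}
Fix $g\in\mathcal K$. If $g\circ\tau_v\ge g$ for all $v\in G$, then
density of the orbits gives $g(y)\ge g(x)$ whenever $|x|=|y|$, and
$g$ would be radial. Hence there are $v\in G$ and a point
$x=(t,\xi)$ with $\langle\xi,v\rangle>0$ and $g(x)>g(\sigma_vx)$.
Since $\sigma_vx\ne x$, this point is neither the origin nor, on the
sphere, its antipode. The function
$$
(y,r,u)\mapsto|\sigma_{(r,u)}y|=d(y,\exp_o(ru))
$$
is therefore smooth near $(x,0,v)$. It equals $|y|$ for $r=0$, and
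its $r$-derivative at $(x,0,v)$ is $-\langle\xi,v\rangle<0$.
Consequently there is a $\theta>0$ such that
$$
|y|-|\sigma_{(r,u)}y|\ge\theta r,\qquad
h(y)-h(\sigma_{(r,u)}y)\ge\theta
$$
whenever $d(y,x)$, $r$, $d(u,v)$, and $\|h-g\|_\infty$ are all less
than $\theta$. For such $h,r,u$, Eq.~\eqref{eq:identity} bounds the
drop from below by $\theta^2m(B_\theta)\,r$. Now cover $\mathcal K$
by finitely many of the neighborhoods $\{\|h-g\|_\infty<\theta\}$.
\end{proof}

\begin{lem}[Radial limits are decreasing]\label{lem:radial}
Let $\omega_i=(r_i,u_i)$ be a sequence with $r_i>0$ such that
\begin{equation}\label{eq:tails}
\liminf_{n\to\infty}\ \dist(S_{\omega_{N+1}\dots\omega_n}f,
\mathcal R)=0
\end{equation}
for all $N\ge0$ and $f\in\Cc(\XX)$. Then
$S_{\omega_1\dots\omega_n}f\to f^*$ uniformly for every
$f\in\Cc(\XX)$.
\end{lem}

\begin{proof}
We first show that each sequence
$f_n=S_{\omega_{N+1}\dots\omega_n}f$ converges. It is relatively
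compact by the Arzel\`a-Ascoli theorem, so it has a radial limit
point $g$. Let $h$ be any limit point. For $k=1,2$ and every $t$, the
integrals $\int_{B_t}f_n^k\,dm$ are nondecreasing in $n$, and hence
$\int_{B_t}h^k\,dm=\int_{B_t}g^k\,dm$. Differentiating in $t$, we
find that $h$ and $g$ have the same mean and variance on each
centered sphere. The variance of $g$ vanishes, so $h=g$.

Set $D=\pi/2$ on the sphere and $D=\infty$ otherwise. As in
\cite[Section 6]{BF}, consider the cones
\begin{equation}\label{eq:cone}
\chi_x=[1-d(\cdot,x)]^+,\qquad\text{which satisfy}\quad
S_\omega\chi_x=\chi_{\tau_\omega x}.
\end{equation}
Folding does not increase $|x|$, and $\chi_o$ is the only radial cone
centered in $B_D$. By the first paragraph,
\begin{equation}\label{eq:point}
\lim_{n\to\infty}\tau_{\omega_n}\cdots\tau_{\omega_{N+1}}x=o
\qquad(N\ge0,\ |x|<D).
\end{equation}

From now on let $f_n=S_{\omega_1\dots\omega_n}f$, with limit
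$g(x)=\phi(|x|)$. Since rearrangement is a contraction, $g^*=f^*$. It
remains to prove that $\phi$ is nonincreasing. Our tool is the
inequality
\begin{equation}\label{eq:carry}
f_n(\tau_{\omega_n}x)\ge f_{n-1}(x).
\end{equation}
Let $r_0\in[0,\infty]$ be the infimum of the subsequential limits of
$\{r_i\}$ that lie in $(0,\infty)$, with $\inf\emptyset=\infty$.

{\em Radii between $r_0/2$ and $D$.} Suppose a subsequence of
$\{\omega_i\}$ converges to $\omega=(r,u)$ with $r>0$. Then
$g\circ\tau_\omega\ge g$ by Eq.~\eqref{eq:carry}. Let $r/2<t<D$. On
the connected set $\{|x|=t\}$, the continuous function
$|\tau_\omega x|$ takes the value $|t-r|<t$ at $(t,u)$ and the value
$t$ at $(t,-u)$. Thus $\phi\ge\phi(t)$ on the interval $[|t-r|,t]$.
If we had $\phi(a)<\phi(b)$ with $r/2<a<b<D$, this would fail at the
smallest $t\in[a,b]$ with $\phi(t)\ge\phi(b)$. Hence $\phi$ is
nonincreasing on $(r/2,D)$, and therefore on $(r_0/2,D)$.

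{\em Radii below $r_0/2$.} Let $0<a<b<\min\{r_0/2,D\}$. The sequence
$\{r_i\}$ has no subsequential limit in $(0,2b]$, so
$$
\eps_N=\sup_{n>N}\ r_n\one_{\{r_n<2b\}}\longrightarrow0
\qquad(N\to\infty).
$$
Given $N$, choose $x_N$ with $|x_N|=b$, and set
$x_n=\tau_{\omega_n}x_{n-1}$ for $n>N$. Then $|x_n|\le b$. By the
triangle inequality, a step with $r_n\ge2b$ does not move the point,
and any other step reduces its distance from $o$ by at most
$r_n\le\eps_N$. By Eq.~\eqref{eq:point}, there is an $n\ge N$ with
$\bigl||x_n|-a\bigr|\le\eps_N$. Eq.~\eqref{eq:carry} gives
$f_n(x_n)\ge f_N(x_N)$. Letting $N\to\infty$, we obtain
$\phi(a)\ge\phi(b)$.

By continuity, $\phi$ is nonincreasing on $[0,D)$, which settles the
cases of $\RR^d$ and $\HH^d$. On the sphere, the antipodal map
commutes with each reflection and exchanges its two half-spaces.
Therefore the map that sends $f(x)$ to $\|f\|_\infty-f(-x)$ commutes
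with each polarization. Applying what we have proved to the image of
$f$ shows that $\phi$ is nonincreasing on $[\pi/2,\pi]$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $N\ge0$, $f\in\Cc(\XX)$, and $\eps>0$. By the Arzel\`a-Ascoli
theorem, the functions $F_n=S_{W_{N+1}\dots W_n}f$ lie in a
non-random compact subset of $\Cc(\XX)$. Let $\mathcal K$ consist of
the members of this subset at distance at least $\eps$ from
$\mathcal R$. Take $G_0,c,\rho$ from Lemma~\ref{lem:drop}, and let
$w_n$ be the corresponding $n$-th term in Eq.~\eqref{eq:hyp}. Since
$F_{n-1}$ is $\F_{n-1}$-measurable and $\I$ never increases,
$$
E\bigl(\I(F_{n-1})-\I(F_n)\mid\F_{n-1}\bigr)\ge
c\,w_n\one_{\{F_{n-1}\in\mathcal K\}}\qquad(n>N).
$$
Taking expectations and summing, we get
$$
c\,E\sum_{n>N}w_n\one_{\{F_{n-1}\in\mathcal K\}}\le\I(f)<\infty.
$$
The $w_n$ are bounded and their sum diverges almost surely. So,
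almost surely, $F_n\notin\mathcal K$ for infinitely many $n$. Letting
$\eps\to0$ along a sequence gives Eq.~\eqref{eq:tails} almost surely
for this $N$ and $f$.

With probability one, Eq.~\eqref{eq:tails} then holds for all $N$ and
all $f$ in a countable dense set. Its left side is a $1$-Lipschitz
function of $f$, so it holds for all $f$, and Lemma~\ref{lem:radial}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}, sufficiency]
Let $G$ be the support of $\beta$. The $i$-th term in
Eq.~\eqref{eq:hyp} is at least the $i$-th term in
Eq.~\eqref{eq:iff}, multiplied by the positive constant
$\min_{v\in G_0}\beta(\{u:d(u,v)<\rho\})$.
\end{proof}

Necessity is proved in Section~\ref{sec:neg}.

\section{Rates of convergence in $\RR^d$}

Our upper bounds for polarizations all come from the following
statement.

\begin{prop}[Rate of convergence in stages]\label{prop:stages}
There is a constant $C_1=C_1(d)$ with the following property. Let
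$L>0$, let $\lambda\ge2$ and $\ell\ge1$ be integers, and set
$\delta_k=L\lambda^{-k}$. Suppose that independent variables
$W_1,\dots,W_n$ are divided into $\ell$ consecutive stages, that the
$n_k$ variables in stage $k$ have distributions bounded below by
$q_k\nu_{\delta_k}$, and that
$$
n_kq_k\ge C_1(\lambda^{d+1}+\ell\log\lambda)\qquad(k=1,\dots,\ell).
$$
Then every bounded $f\ge0$ supported in $B_L$ satisfies
\begin{equation}\label{eq:stages1}
E\|S_{W_1\dots W_n}f-f^*\|_1\le(2d+1)\,m(B_L)\,\|f\|_\infty\,
\lambda^{-\ell}.
\end{equation}
If $f$ is continuous with modulus $\eta$, then
\begin{equation}\label{eq:stagesinf}
E\|S_{W_1\dots W_n}f-f^*\|_\infty\le5\,\eta(L\lambda^{-\ell}).
\end{equation}
\end{prop}

Three lemmas describe a single stage. Fix $\delta>0$, put
$s=\delta/3$ and $\iota(x)=\lfloor|x|/s\rfloor$, and divide $\RR^d$
into the {\bf shells} $\Sigma_j=\{\iota=j\}$, $j\ge0$. Their volumes
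increase with $j$, and
\begin{equation}\label{eq:shell}
(j+1)^{d-1}\le\frac{m(\Sigma_j)}{m(B_s)}\le d\,(j+1)^{d-1}.
\end{equation}
Given a bounded set $A$, we call its points {\bf particles} and the
points of its complement {\bf holes}. A shell is {\bf heavy} if $A$
occupies at least half of its volume, and {\bf light} otherwise. A
particle in $\Sigma_{j+1}$ is {\bf mobile} if $\Sigma_j$ is light,
and a hole in $\Sigma_j$ is mobile if $\Sigma_{j+1}$ is heavy.

Let $T_{A,\omega}$ be the map that exchanges $x$ with
$\sigma_\omega x$ whenever $x$ is a particle, $\sigma_\omega x$ is a
hole, and $|\sigma_\omega x|<|x|$, and that fixes all other points.
It is a volume-preserving bijection of $\RR^d$ that carries $A$ onto
$S_\omega A$. It moves particles only inward, and holes only outward.

\begin{lem}[Motion of mobile points]\label{lem:mobile}
If $x$ is mobile and $W$ has distribution $\nu_\delta$, then
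$T_{A,W}$ moves $x$ to a different shell with probability at least
$p=(8d\,3^d)^{-1}$.
\end{lem}

\begin{proof}
Let $\Sigma_j$ be the neighboring shell that makes $x$ mobile. The
points of $\Sigma_j$ of the kind opposite to $x$ fill at least half
of it, and it suffices that $\sigma_Wx$ be one of them. If $x\ne o$,
discard those that make an angle less than $\pi/4$ with $x$. Since
$\RR^d$ contains four disjoint cones of this aperture, the remaining
set $Y$ has $m(Y)\ge m(\Sigma_j)/4$. For $y\in Y$,
$$
(|x|+|y|)\sin\tfrac\pi8\le|x-y|\le3(j+1)s.
$$

We have $\sigma_{(r,u)}x=x+tu$ with $t=r-2\langle x,u\rangle$, and
$|x+tu|^2=|x|^2+tr$. The reflection that maps $x$ to $y\in Y$ thus has
parameter
$$
0<r=\frac{\bigl||x|^2-|y|^2\bigr|}{|x-y|}
\le\frac{2s}{\sin(\pi/8)}<6s=2\delta.
$$
Polar coordinates about $x$ give $dr\,du=|x-y|^{1-d}\,dy$, as in
\cite[Lemma 5.1]{BF}. By Eq.~\eqref{eq:shell},
$$
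P(\sigma_Wx\in Y)=\frac{\int_Y|x-y|^{1-d}\,dy}{6s\,d\,m(B_1)}
\ge\frac{3^{1-d}}{24d}=p.\qedhere
$$
\end{proof}

Let $A^*=B_\rho$. Particles outside $B_{\rho+\delta}$ and holes inside
$B_{\rho-\delta}$ will be called {\bf stray}. Given an integer
$\lambda\ge2$, set
$$
j_0=\lfloor\rho/s\rfloor,\qquad j_1=\max\{j_0-3\lambda,0\},\qquad
\kappa=\tfrac12m(\Sigma_{j_1}).
$$

\begin{lem}[Dichotomy]\label{lem:dich}
Suppose that $A^*=B_\rho$ and
\begin{equation}\label{eq:sandwich}
B_{\rho-\lambda\delta}\subset A\subset B_{\rho+\lambda\delta}.
\end{equation}
Then at least one of the following holds:
\begin{enumerate}
\item[(i)] the mobile particles, or the mobile holes, have volume at
least $\kappa$;
\item[(ii)] every stray point is mobile.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that some $\Sigma_j$ is light and $\Sigma_{j+1}$ is
heavy. Shells of index less than $j_1$ are contained in $A$, so
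$j\ge j_1$. The particles in $\Sigma_{j+1}$ are mobile, and (i) holds.

Otherwise there is a $k\ge0$ such that $\Sigma_j$ is heavy precisely
for $j<k$. Then all particles with $\iota\ge k+1$ and all holes with
$\iota\le k-2$ are mobile. If $k\ge j_0+3$, this includes the holes in
$B_{(j_0+2)s}$. Since $m(A)=m(B_\rho)$, their volume is at least
$m(\Sigma_{j_0+1})\ge\kappa$. If $k\le j_0-2$, it includes the
particles outside $B_{(j_0-1)s}$, whose volume is at least
$m(\Sigma_{j_0-1})\ge\kappa$. Finally, let $j_0-1\le k\le j_0+2$. A
stray particle has $\iota\ge j_0+3\ge k+1$, and a stray hole has
$\iota\le j_0-3\le k-2$, so (ii) holds.
\end{proof}

We measure the stray volume by
$$
e_\delta(A)=2\max\bigl\{m(A\setminus B_{\rho+\delta}),\
m(B_{\rho-\delta}\setminus A)\bigr\}.
$$

\begin{lem}[One stage]\label{lem:stage}
Let $A$ be bounded with $A^*=B_\rho$. If $W_1,\dots,W_n$ are
independent, with distributions bounded below by $q\nu_\delta$, then
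$$
E\,e_\delta(S_{W_1\dots W_n}A)\le e_{\lambda\delta}(A)
+2m(B_{\rho+\lambda\delta})\exp\bigl(C_0\lambda^{d+1}-pqn/4\bigr),
$$
where $C_0$ depends only on $d$.
\end{lem}

\begin{proof}
Assume first that Eq.~\eqref{eq:sandwich} holds. It then holds for
each $A_i=S_{W_1\dots W_i}A$. Define
$$
\Phi(A)=\int_A\iota\,dx-\int_{B_\rho}\iota\,dx
=\int_{A\triangle B_\rho}|\iota-j_0|\,dx\ \ge0.
$$
The set $A\triangle B_\rho$ lies in the shells with
$j_1\le j\le j_0+3\lambda$. There are at most $6\lambda+1$ of them,
each of volume at most $2d(6\lambda+1)^{d-1}\kappa$ by
Eq.~\eqref{eq:shell}, and $|\iota-j_0|\le3\lambda$ on each. Therefore
$\Phi(A)\le d(6\lambda+1)^{d+1}\kappa$. With $T=T_{A,\omega}$, we have
\begin{equation}\label{eq:Phi}
\Phi(A)-\Phi(S_\omega A)=\int_A(\iota-\iota\circ T)\,dx
=\int_{\RR^d\setminus A}(\iota\circ T-\iota)\,dx,
\end{equation}
and both integrands take nonnegative integer values.

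Tag a point $X_0=x$, and let $X_i=T_{A_{i-1},W_i}X_{i-1}$. If $X_i$
is stray for $A_i$, then $X_{i-1}$ was stray for $A_{i-1}$, and
$|\iota(X_i)-j_0|\le|\iota(X_{i-1})-j_0|$. Set
$$
\Psi_i=\frac{2}{p\kappa}\Phi(A_i)+|\iota(X_i)-j_0|,\qquad
Z_i=2^{\Psi_i}\one_{\{X_i\text{ is stray for }A_i\}}.
$$
Then $Z_i\le Z_{i-1}$. Moreover $Z_0\le\exp(C_0\lambda^{d+1})$, and
$Z_0=0$ unless $x\in B_{\rho+\lambda\delta}$.

We claim that, given $W_1,\dots,W_{i-1}$, we have $Z_i\le Z_{i-1}/2$
with probability at least $pq/2$. It is enough to prove the bound
$p/2$ when $W_i$ has distribution $\nu_\delta$ and $X_{i-1}$ is stray.
Apply Lemma~\ref{lem:dich} to $A_{i-1}$. In case (ii), the tagged
point changes shells with probability at least $p$. When it does,
either it ceases to be stray or $\Psi$ drops by at least one. In case
(i), let $V\in[\kappa,\infty)$ be the volume of the mobile set in
question, and let $V'$ be the volume of the part of it that changes
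shells. By Lemma~\ref{lem:mobile} and Fubini's theorem,
$EV'\ge pV$. Since $V'\le V$, it follows that
$P(V'\ge pV/2)\ge p/2$. On this event $\Phi$ drops by at least
$p\kappa/2$, by Eq.~\eqref{eq:Phi}. The claim follows.

We conclude that
$$
P(X_n\text{ is stray for }A_n)\le EZ_n\le(1-pq/4)^nZ_0.
$$
The map $x\mapsto X_n$ is a volume-preserving bijection, and
$e_\delta(A_n)$ is at most twice the volume of the stray points.
Integration over $x$ proves the lemma under
Eq.~\eqref{eq:sandwich}.

For general $A$, let $a=m(A\setminus B_{\rho+\lambda\delta})$ and
$b=m(B_{\rho-\lambda\delta}\setminus A)$. Remove the first of these
sets from $A$ and add the second. Then restore the original volume by
adding or removing a set of volume $|a-b|$ between the two balls. The
result $A'$ satisfies Eq.~\eqref{eq:sandwich}, and
$m(A\triangle A')\le a+b+|a-b|=e_{\lambda\delta}(A)$. The polarized
sets $A_n$ and $A_n'$ have equal volume, so
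$$
e_\delta(A_n)\le e_\delta(A_n')+m(A_n\triangle A_n')
\le e_\delta(A_n')+e_{\lambda\delta}(A).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stages}]
Take $C_1=\frac4p\max\{C_0,2d+4\}$ and write $\delta=\delta_\ell$. If
$A\subset B_L$, then $e_{\delta_0}(A)=0$. We apply
Lemma~\ref{lem:stage} to each stage, conditionally on the preceding
ones, and find for $A_n=S_{W_1\dots W_n}A$ that
\begin{equation}\label{eq:e}
E\,e_\delta(A_n)\le2\ell\,m(B_{2L})\,\lambda^{-(2d+4)\ell}
\le\lambda^{-2\ell}m(B_\delta).
\end{equation}
Furthermore,
$$
m(A_n\triangle A^*)=2m(A^*\setminus A_n)
\le e_\delta(A_n)+2d\,m(B_L)\lambda^{-\ell}.
$$
Integrating over the level sets of $f$ yields
Eq.~\eqref{eq:stages1}.

Now let $f\ne0$ be continuous, and put $F_n=S_{W_1\dots W_n}f$ and
$\gamma=\eta(\delta)$. By subadditivity,
$\|f\|_\infty\le\eta(L)\le\lambda^\ell\gamma$. By Eq.~\eqref{eq:e},
the random variable
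$$
Q=\int_0^{\|f\|_\infty}e_\delta(\{F_n>t\})\,dt
$$
has expectation at most $\lambda^{-\ell}\gamma\,m(B_\delta)$.

Suppose that $F_n(x)>f^*(x)+4\gamma$ for some $x$, and let
$2\gamma<t-f^*(x)<3\gamma$. Then $F_n>t$ on $B_\delta(x)$, while
$f^*<t$ on $B_{2\delta}(x)$. So $B_\delta(x)$ consists of stray
particles of $\{F_n>t\}$. Likewise, if $F_n(x)<f^*(x)-4\gamma$, then
$B_\delta(x)$ consists of stray holes for $2\gamma<f^*(x)-t<3\gamma$.
In both cases $Q\ge2\gamma\,m(B_\delta)$. By Markov's inequality,
$P(\|F_n-f^*\|_\infty>4\gamma)\le\lambda^{-\ell}$. Since always
$\|F_n-f^*\|_\infty\le\|f\|_\infty\le\lambda^\ell\gamma$, we obtain
Eq.~\eqref{eq:stagesinf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}a]
For $M=2,4,8,\dots$, form a block of independent variables as in
Proposition~\ref{prop:stages}, with $e^M$ in place of $L$, with
$q_k=1$, and with
$$
\lambda=\bigl\lceil M^{\frac1{d+1}}\bigr\rceil,\qquad
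\ell=\Bigl\lceil\frac{(d+1)M}{\log\lambda}\Bigr\rceil,\qquad
n_k=\bigl\lceil C_1(\lambda^{d+1}+\ell\log\lambda)\bigr\rceil.
$$
The block has $O(M/\log M)$ stages of length $O(M)$, with constants
that depend only on $d$. Concatenate the blocks. Those up to and
including block $2M$ have total length $O(M^2/\log M)$. If $M$ labels
the last block completed by time $n$, then $n=O(M^2/\log M)$, that
is, $M\ge c'\sqrt{n\log n}$.

For large $n$ we have $e^M\ge L$, and we may apply the proposition to
this block, conditionally on the earlier ones. Since
$\lambda^{-\ell}\le e^{-(d+1)M}$, the expected errors are at most
$(2d+1)m(B_1)\|f\|_\infty e^{-M}$ and $5\eta(e^{-M})$, respectively.
Later steps do not increase them. Take $c=c'/2$.
\end{proof}

The proposition also improves the known rates for i.i.d.\ sequences.

\begin{cor}[Rate of convergence for i.i.d.\ polarizations]
\label{cor:iid}
Let $f\in\Cc(\RR^d)$ have support in $B_L$ and modulus $\eta$, and
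let $n\ge2$.
\begin{enumerate}
\item[(a)] If the $W_i$ are i.i.d.\ with distribution $\nu_L$, then
$$
E\|S_{W_1\dots W_n}f-f^*\|_\infty\le5\,\eta\bigl(C(d)\,L\,
n^{-1}\log n\bigr).
$$
\item[(b)] For $0<\theta<1/3$, there is a distribution, depending only
on $d$, $L$, and $\theta$, whose i.i.d.\ sequence has expected error at most
$5\,\eta(2Le^{-cn^\theta})$, where $c=c(d,\theta)>0$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\lambda=2$. For (a), we have $\nu_L\ge2^{-k}\nu_{\delta_k}$, so
$\ell$ stages require $O(\ell2^\ell)$ steps. For (b), use the
probability measure $\sum_kq_k\nu_{\delta_k}$ with $q_k$ proportional
to $k^{2-1/\theta}$. Then $\ell$ stages require
$O(\ell^{1/\theta})$ steps. In each case choose $\ell$ as large as
$n$ permits, noting that Eq.~\eqref{eq:stagesinf} is trivial for
$\ell=0$.
\end{proof}

For Lipschitz functions, part (a) replaces the rate $n^{-1/(d+1)}$ of
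\cite[Proposition 5.2]{BF} by $n^{-1}\log n$.

We turn to Steiner symmetrization, and write $\J(A)=\J(\one_A)$.

\begin{lem}[Contraction of the excess moment]\label{lem:J}
If $\int_A|x|^2\,dx<\infty$ and $U$ is uniform on $\SS^{d-1}$, then
$E\,\J(S_UA)\le(1-1/d)\,\J(A)$, with equality if $A$ is a ball.
\end{lem}

\begin{proof}
Let $Y\subset\RR$ have length $a<\infty$, and let $\psi(t)$ be the
length of $Y\cap(-\infty,t)$. The map $\psi$ is $1$-Lipschitz and
sends Lebesgue measure on $Y$ to Lebesgue measure on $(0,a)$. Hence
$$
\int_{Y^*}t^2\,dt=\frac{a^3}{12}
=\frac14\int_Y\!\int_Y|\psi(t)-\psi(t')|\,dt\,dt'
\le\frac14\int_Y\!\int_Y|t-t'|\,dt\,dt',
$$
with equality for intervals. We apply this on each line parallel to
$u$, and obtain
$$
\int_{S_uA}|x|^2dx\le\int_A\bigl(|x|^2-\langle x,u\rangle^2\bigr)dx
+\frac14\int_A\int_\RR\one_A(x+tu)\,|t|\,dt\,dx.
$$
Averaging over $u$ and using polar coordinates about $x$ gives
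\begin{equation}\label{eq:chord}
E\int_{S_UA}|x|^2dx\le\Bigl(1-\frac1d\Bigr)\int_A|x|^2dx
+\frac1{2d\,m(B_1)}\int_A\!\int_A|x-y|^{2-d}\,dx\,dy,
\end{equation}
with equality for convex sets, in particular for $A^*$. The kernel
$|x|^{2-d}$ is radial and nonincreasing. By the Riesz rearrangement
inequality~\cite[Theorem 3.7]{LL}, the double integral for $A$ is at
most that for $A^*$. Subtracting the identity for $A^*$ from
Eq.~\eqref{eq:chord} proves the claim. For a ball, each step is an
equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Steiner}]
Eq.~\eqref{eq:J} follows by iterating Lemma~\ref{lem:J} and
integrating over level sets. Since $S_u$ maps balls to balls, so does
the equality statement.

Let $A^*=B_\rho$ with $\rho>0$, and set
$\alpha(A)=m(A\setminus A^*)/m(A)$. For given $\alpha$, the value of
$\J(A)$ is smallest when $A\setminus A^*$ and $A^*\setminus A$ are
annuli adjacent to $\partial B_\rho$. Thus
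$$
\J(A)\ge\rho^2m(A)\int_0^\alpha\bigl((1+t)^{2/d}-(1-t)^{2/d}\bigr)dt
\ge\frac2d\,\rho^2m(A)\,\alpha^2,
$$
because the integrand is at least $4t/d$. If $A\subset B_L$, then
$\J(A)\le L^2m(A)$. By Eq.~\eqref{eq:J} and Jensen's inequality,
\begin{equation}\label{eq:alpha}
E\,\alpha(S_{U_1\dots U_n}A)\le\sqrt{\frac d2}\;\frac L\rho\;
e^{-\frac n{2d}}.
\end{equation}
Multiply by $2m(A)$, use that $m(A)L/\rho\le m(B_L)$, and integrate
over level sets to obtain Eq.~\eqref{eq:S1}.

Finally, let $F_n=S_{U_1\dots U_n}f$ and $0<\delta\le L$. Averaging
$|F_n-f^*|$ over balls of radius $\delta$ shows that
$$
\|F_n-f^*\|_\infty\le2\eta(\delta)+\|F_n-f^*\|_1/m(B_\delta).
$$
Since $\|f\|_\infty\le\eta(L)\le2(L/\delta)\eta(\delta)$, the
expectation is at most
$$
\bigl(2+2\sqrt{2d}\,(L/\delta)^{d+1}e^{-\frac n{2d}}\bigr)\,
\eta(\delta).
$$
The choice $\delta=Le^{-n/(2d(d+1))}$ gives Eq.~\eqref{eq:Sinf}.
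\end{proof}

\section{Negative results}\label{sec:neg}

Both lower bounds track the center of a ball, following the idea of
\cite[Proposition 6.1]{BF}. Let $x=(t,\xi)$, with $t<\pi/2$ on the
sphere. The triangle inequality and the law of cosines show that
\begin{equation}\label{eq:fold}
|\tau_{(r,u)}x|\ge|x|-r,\qquad\text{and}\qquad
\tau_{(r,u)}x=x\ \text{ if }r\ge2|x|\text{ or }
\langle u,\xi\rangle\le0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:iff}, necessity]
Suppose the series in Eq.~\eqref{eq:iff} converges for some $\rho$.
Choose $\xi$ such that $b=\beta(\{u:\langle u,\xi\rangle\le0\})>0$,
and let $a=(t,\xi)$ with $0<t<\min\{\rho/2,1\}$. Choose $N$ so that
the terms of the series with $i>N$ add up to less than $t/4$. By
independence and Markov's inequality, with probability at least
$b^N/2$ we have both
$$
\langle U_i,\xi\rangle\le0\ \text{ for all }i\le N
\qquad\text{and}\qquad\sum_{i>N}R_i\one_{\{R_i<\rho\}}\le t/2.
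$$
On this event, Eq.~\eqref{eq:fold} gives
$|\tau_{W_n}\cdots\tau_{W_1}a|\ge t/2$ for all $n$. By
Eq.~\eqref{eq:cone}, the polarizations of $\chi_a$ do not converge to
$\chi_a^*=\chi_o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}b]
We use a function that is off-center at every scale. Fix a unit
vector $\xi$, let $g$ be the Minkowski functional of the ball
$B_1(\xi/2)$, and set $f=[1-g]^+$. This function is $2$-Lipschitz,
$f^*(x)=[1-|x|]^+$, and
$$
\{f>1-t\}=B_t(t\xi/2)\qquad(0<t\le1).
$$
The corresponding level set of $F_n=S_{W_1\dots W_n}f$ is the ball of
radius $t$ about $a_n(t)=\tau_{W_n}\cdots\tau_{W_1}(t\xi/2)$. At a
point of its boundary nearest to the origin, $F_n=1-t$ and
$f^*=1-t+|a_n(t)|$. Hence
\begin{equation}\label{eq:center}
\|F_n-f^*\|_\infty\ge|a_n(t)|\qquad(0<t\le1).
\end{equation}

Let $\ell=\lceil\sqrt{n/\log n}\,\rceil$ and $t_k=(4n)^{-k}$.
Condition on $R_1,\dots,R_n$. The $U_i$ remain independent and
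symmetric. For some $k\in\{0,\dots,\ell-1\}$, at most $n/\ell$ of the
$R_i$ lie in $(t_{k+1},t_k]$. We follow the center $a_i(t_k)$, using
Eq.~\eqref{eq:fold}. Steps with $R_i>t_k$ do not move it. Steps with
$R_i\le t_{k+1}$ reduce its norm by at most $nt_{k+1}=t_k/4$ in total.
Each remaining step leaves it in place with probability at least
$1/2$, given the past. So $|a_n(t_k)|\ge t_k/4$ with conditional
probability at least $2^{-n/\ell}$. By Eq.~\eqref{eq:center}, and
since $4n\le n^3$,
$$
E\|F_n-f^*\|_\infty\ge\tfrac14(4n)^{-(\ell-1)}\,2^{-n/\ell}
\ge\tfrac14e^{-4\sqrt{n\log n}}.\qedhere
$$
\end{proof}

\noindent{\em Remark.} The same function shows that
Corollary~\ref{cor:iid}a is sharp up to the logarithm. For $L=2$, all
of $R_1,\dots,R_n$ exceed $1/n$ with probability at least $3/4$, and
then Eq.~\eqref{eq:center} with $t=1/n$ gives an error of at least
$1/(2n)$.

\section{Compact sets}

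Under a mild regularity assumption, our rates carry over to the
Hausdorff distance $d_H$. We use the auxiliary function
of~\cite[Proposition 7.1]{BF}.

\begin{prop}[Rate of convergence in Hausdorff distance]
Let $K\subset\RR^d$ be compact with $m(K)>0$, and suppose that
$m(\{\dist(\cdot,K)<t\})\le m(K)+bt$ for some $b$ and all $0<t\le1$.
There are constants $C,c>0$ such that the sequences of
Theorems~\ref{thm:rate}a and~\ref{thm:Steiner} satisfy
$$
E\,d_H(S_{W_1\dots W_n}K,K^*)\le Ce^{-c\sqrt{n\log n}},\qquad
E\,d_H(S_{U_1\dots U_n}K,K^*)\le Ce^{-cn}.
$$
\end{prop}

\begin{proof}
Let $f=[1-\dist(\cdot,K)]^+$, let $K_n$ and $F_n$ be the images of
$K$ and $f$ after $n$ steps, and put $\eps=\|F_n-f^*\|_\infty$.
Suppose that $\eps<1$. On $K_n$ we have $F_n=1$ and hence
$f^*\ge1-\eps$. So $K_n$ lies in the closed centered ball of volume
$m(K)+b\eps$. Its points are thus within $O(\eps)$ of $K^*$, and
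$m(K^*\setminus K_n)=m(K_n\setminus K^*)\le b\eps$. If a point of
$K^*$ has distance at least $t$ from $K_n$, where $t$ is at most the
radius of $K^*$, then $K^*\setminus K_n$ contains a ball of radius
$t/2$. As the $K_n$ are uniformly bounded, it follows in all cases that
$d_H(K_n,K^*)\le C_K\,\eps^{1/d}$. Apply the two theorems to $f$ and
use Jensen's inequality.
\end{proof}

For convex bodies, where Steiner symmetrals are taken to be closed,
the dependence on the dimension can be made explicit.

\begin{prop}[Steiner symmetrization of convex bodies]
\label{prop:convex}
For $0<\eps\le1/2$, every convex body $K\subset\RR^d$ can be
transformed by at most $3d^2\log(4/\eps)$ Steiner symmetrizations into
a body $K'$ with
$$
(1-\eps)K^*\subset K'\subset(1+\eps)K^*.
$$
\end{prop}

\begin{proof}
Scale so that $K^*=B_1$. By John's theorem~\cite{J}, $K$ lies in an
ellipsoid of volume at most $d^d\,m(K)$. Symmetrization in the $d$
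coordinate directions turns it into a centered ellipsoid, and $d-1$
further symmetrizations turn a centered ellipsoid into a ball
\cite[Remark after Lemma 6.3]{BF}. After these $2d-1$ steps, the body
lies in the closure of $B_d$. By Eq.~\eqref{eq:alpha}, some choice of
$\lceil2d^2\log(4/\eps)+3d\log d\rceil$ more directions yields a
convex body $K'$ with
$$
m(K'\setminus B_1)=m(B_1\setminus K')<m(B_{\eps/4}).
$$
Since $3d\log d+2d\le d^2\log8$, the total number of steps is as
claimed.

If $K'$ missed a point of $B_{1-\eps}$, a separating hyperplane would
cut off a ball of radius $\eps/2$ in $B_1\setminus K'$. Hence
$K'\supset B_{1-\eps}\supset B_{1/2}$. If $K'$ contained a point $x$
with $|x|=1+\eps$, then by convexity it would contain
$B_{\eps/4}((1-\eps/2)x)$, which is disjoint from $B_1$. Hence
$K'\subset B_{1+\eps}$.
\end{proof}

\end{document}
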